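\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openproblem}{Open Problem}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}

\title{Constant-depth minimization with an NP oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{depth-$d$ minimization problem} asks for the smallest depth-$d$ formula equivalent to a given one. It lies in $\NP^{\NP}$. For $d\ge3$, Buchfuhrer and Umans proved that exact minimization is complete for this class under Turing reductions, and they left its approximability open.

We show that for every $d\ge3$ and $\eps>0$, the problem is $\NP^{\NP}$-hard to approximate within $N^{1-\eps}$ under randomized reductions, where $N$ is the size of the input. This ratio is optimal, since returning the input achieves ratio $N$. Under deterministic many-one reductions, we show that it is $\NP^{\NP}$-hard to distinguish size $s$ from size $s^A$, for every constant $A$. Both results hold for circuits as well as formulas.

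The depth bound cannot be relaxed: with one more layer, a classical $\BPP^{\NP}$ learning algorithm comes within a fixed polynomial of the optimum. Our proofs turn a gap in the size of a single certificate into a gap in the size of an entire circuit.
\end{abstract}

\section{Introduction}

A \emph{depth-$d$ circuit} has at most $d$ layers of unbounded fan-in AND and OR gates, with literals as inputs. It is a \emph{formula} if each gate feeds at most one other gate. Depth-$2$ formulas are DNFs and CNFs. A DNF for $f$ is a list of certificates that together cover $f^{-1}(1)$, so a small formula of low depth can be seen as a short explanation of $f$ on all inputs at once. We study the task of finding one.

\begin{quote}
\textbf{Depth-$d$ Minimization:} Given a depth-$d$ formula $F$, find an equivalent depth-$d$ formula that is as small as possible.
\end{quote}

\paragraph{Minimization and the polynomial hierarchy.}
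One can guess a small formula and test equivalence with an $\NP$ oracle, so the problem is in $\NP^{\NP}$. Formula minimization is the example with which Meyer and Stockmeyer \cite{MS72} introduced the polynomial hierarchy. An unsatisfiable formula has a trivial equivalent, so good approximations cannot be expected without an oracle. The question is what can be done \emph{with} one.

Blanc, Koch, Lange, Strassle, and Tan \cite{BKLST} studied this question for single certificates. They found that the answer depends on the promise. If every input has a short certificate, then a $\BPP^{\NP}$ algorithm finds one that is only polynomially longer. If only the given input is promised to have one, then approximating its length is $\NP^{\NP}$-hard, with an optimal ratio. The existence of a small formula is a promise about all inputs, so one might hope that minimization falls on the easy side.

\paragraph{Prior hardness results.}
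Umans proved that DNF minimization is $\NP^{\NP}$-complete \cite{Uma01} and is hard to approximate within some fixed power of the input size \cite{Uma99}. Buchfuhrer and Umans \cite{BU11} proved completeness for formulas of each depth $d\ge3$, and of unbounded depth. Their reductions are Turing reductions, are specific to formulas, and produce no gap. They asked for many-one reductions, for results on circuits, and for hardness of approximation. A separate line of work takes the truth table as input, which places the problem in $\NP$; see Ilango \cite{Ila20} for constant-depth formulas.

\subsection{Our results}

We answer these three questions for every constant depth $d\ge 3$. Our first theorem gives the optimal inapproximability ratio.

\begin{theorem}\label{thm:main}
Fix $d\ge3$ and $\eps>0$. Given a depth-$d$ formula $F$ with $N$ leaves, it is $\NP^{\NP}$-hard under randomized polynomial-time reductions to distinguish the following cases.
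\begin{itemize}
\item[$\circ$] \textnormal{YES:} $F$ is equivalent to a depth-$d$ formula with at most $N^{\eps}$ leaves.
\item[$\circ$] \textnormal{NO:} Every depth-$d$ circuit equivalent to $F$ has at least $N^{1-\eps}$ gates.
\end{itemize}
\end{theorem}

The YES case bounds the leaves of a formula and the NO case bounds the gates of a circuit. The theorem therefore applies to both models, whether size counts gates, wires, or leaves. Unless the polynomial hierarchy collapses to $\BPP^{\NP}$, no efficient algorithm with an $\NP$ oracle improves on the trivial ratio $N$ by any fixed power of $N$.

Our second theorem uses no randomness. It still rules out every polynomial in the optimum.

\begin{theorem}\label{thm:det}
Fix $d\ge3$ and $A\ge1$. There is an $\eta>0$ such that, given a depth-$d$ formula $F$ with $N$ leaves and an integer $s\ge N^{\eta}$, it is $\NP^{\NP}$-hard under deterministic many-one reductions to distinguish the following cases.
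\begin{itemize}
\item[$\circ$] \textnormal{YES:} $F$ is equivalent to a depth-$d$ formula with at most $s$ leaves.
\item[$\circ$] \textnormal{NO:} Every depth-$d$ circuit equivalent to $F$ has more than $s^A$ gates.
\end{itemize}
\end{theorem}

In particular, the decision versions of depth-$d$ formula and circuit minimization are $\NP^{\NP}$-complete under many-one reductions.

\paragraph{The effect of one more layer.}
Both theorems are tight in the depth allowed to the output. The next statement is essentially due to Bshouty, Cleve, Gavald\`a, Kannan, and Tamon \cite{BCGKT}. Section~\ref{sec:alg} recalls the proof.

\begin{proposition}\label{prop:alg}
Let $f:\zo^v\to\zo$ be given by a circuit, and suppose that $f$ has a depth-$d$ circuit with at most $s$ gates. A randomized algorithm with an $\NP$ oracle finds a depth-$(d+1)$ circuit for $f$ with $O(v^2s)$ gates, with high probability, in time polynomial in $s$ and the input size.
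\end{proposition}

A formula with $s$ leaves depends on at most $s$ variables, which the oracle can identify. So in the YES case of Theorem~\ref{thm:det}, one can find a circuit with $O(s^3)$ gates at depth $d+1$, but not even one with $s^{100}$ gates at depth $d$, unless the hierarchy collapses.

\section{Proof overviews}

\subsection{From one certificate to a whole DNF}

Like \cite{BKLST}, we start from {\sc Monotone Minimum Weight Word}. An instance is a DNF $\varphi(x,y)$, and $x$ is \emph{accepted} if $\varphi(x,y)=1$ for all $y$. Either a short list of ones forces acceptance, or only very long lists do.

We follow a plan that goes back to Umans \cite{Uma01}. We plant a large set $\Gamma$ of $1$-inputs, which the input formula lists one by one, and we give the rest of the function a small DNF. A short witness should cover $\Gamma$ with a few terms. Without one, little should be gained over listing $\Gamma$.

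\paragraph{A construction that fails.}
Suppose we let $f=1$ on $\Gamma$ and $f=\varphi$ elsewhere. Any term of $\varphi$ is then an implicant of $f$, and it may cover a constant fraction of $\Gamma$. The trouble is that fixing a few bits of $y$ removes the universal quantifier.

\paragraph{The repair.}
We give each way of leaving $\Gamma$ its own copy of $y$. A short term touches few copies. We can then leave $\Gamma$ along untouched coordinates, reach a rejected $x$, and write a refutation in every copy that has become relevant. This is similar in spirit to the relativization of formulas in proof complexity; see \cite{AM20}.

We also need $\Gamma$ to be much larger than the DNF for its complement. We take $\Gamma$ to be a product of $z$ sets of size $M$. Then $\Gamma$ has size $M^z$, while its complement has a DNF of size roughly $zM$.

\subsection{From DNFs to depth $d$}

We next replace each variable by a gadget of depth $d-1$. Random restrictions turn a depth-$d$ circuit for the composed function into an OR of $c$-CNFs for $f$ or $\neg f$. The width $c$ is a constant, but it grows with the desired gap, because the circuit may be polynomially larger than the gadget. We therefore need a lower bound against ORs of $c$-CNFs for every constant $c$.

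This is the main difficulty. One $c$-CNF can enforce all the local constraints that hold on a subset of $\Gamma$, and these may force $x$ to be accepted. We show that each satisfying assignment of a $c$-CNF either has a short certificate or satisfies one of a few large families of disjoint clauses. The construction above excludes short certificates. To handle disjoint clauses, we build $\Gamma$ from tables that look random. Fully random tables give Theorem~\ref{thm:main}, and tables with limited independence give Theorem~\ref{thm:det}.

\section{Discussion and future work}

Our results place the boundary between $\BPP^{\NP}$ and $\NP^{\NP}$ for constant-depth minimization at a single layer of gates. Two limitations remain. The optimal ratio uses a randomized reduction, and our lower bound depends on the switching lemma.

\begin{openproblem}
Does Theorem~\ref{thm:main} hold under deterministic reductions?
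\end{openproblem}

It would suffice to construct explicit tables with the guarantee of Lemma~\ref{lem:random}.

\begin{openproblem}
Does Theorem~\ref{thm:det} hold for constant-depth circuits with parity gates?
\end{openproblem}

For circuits of unbounded depth, the proof of Proposition~\ref{prop:alg} shows that no analogue of Theorem~\ref{thm:det} should be expected.

\section{Basic results used in the proofs}

\paragraph{Notation.}
Logarithms have base $2$. A $c$-CNF has at most $c$ literals in each clause, on distinct variables. A set $U$ of variables is a \emph{certificate} for $f$ at $w$ if $f$ is constant on the inputs that agree with $w$ on $U$. Asymptotic notation hides constants that depend on the fixed parameters. We assume that $n$ is large, since bounded instances can be solved directly.

\begin{theorem}[Umans \cite{Uma99}; Ta-Shma, Umans, and Zuckerman \cite{TSUZ}]\label{thm:mmww}
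For every $\delta>0$ there is an integer $b$ such that the following problem is $\NP^{\NP}$-hard under many-one reductions. The input is an integer $k\ge1$ and a DNF $\varphi(x,y)$ with $x\in\zo^n$. It has at most $n^b$ variables and at most $n^b$ terms, each with at most three literals. The set of accepted $x$ is promised to be nonempty and closed upward. The cases are:
\begin{itemize}
\item[$\circ$] \textnormal{YES:} Some accepted $x$ has at most $k$ ones.
\item[$\circ$] \textnormal{NO:} Every accepted $x$ has more than $K:=kn^{1-\delta}$ ones.
\end{itemize}
\end{theorem}

This is usually stated with a polynomial-size circuit in place of $\varphi$. To obtain a DNF, add a variable to $y$ for each gate, and let $\varphi$ say that some gate is evaluated wrongly or the output is $1$. An instance with $K\ge n$ cannot be a NO instance. We therefore assume that $K<n$, so that $k<n^\delta$.

The next fact is the standard result of applying H{\aa}stad's switching lemma once per layer.

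\begin{fact}[\cite{Has86,Bea94}]\label{fact:switch}
For every $e\ge1$ there is a constant $\kappa$ with the following property. Take a depth-$e$ circuit with at most $G$ gates and an integer $t\ge1$. Leave each variable free independently with probability $1/(\kappa t^{e-1})$, and fix the others uniformly at random. Except with probability $\kappa G2^{-t}$, the restricted function has a decision tree of depth at most $t$.
\end{fact}

\begin{fact}[Paturi, Pudl\'ak, and Zane \cite{PPZ}]\label{fact:ppz}
A $c$-CNF on $v$ variables has at most $2^{v-v/c}$ satisfying assignments with no satisfying Hamming neighbor.
\end{fact}

\begin{fact}[Bellare and Rompel \cite{BR94}]\label{fact:br}
Let $\tau\ge4$ be even. If $Z$ is a sum of $\tau$-wise independent $[0,1]$-valued random variables and has mean $E$, then
$\Pr[|Z-E|\ge\Delta]\le8\big((\tau E+\tau^2)/\Delta^2\big)^{\tau/2}$ for all $\Delta>0$.
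\end{fact}

\section{A structural result for narrow CNFs}

Fix positive integers $c$ and $Q$. A \emph{matching} is a family of $Q$ nonempty clauses, each of width at most $c$, on pairwise disjoint sets of variables. An assignment \emph{satisfies} a matching if it satisfies all of its clauses. The next lemma uses the induction on disjoint clauses from Furst, Saxe, and Sipser \cite{FSS}.

\begin{lemma}\label{lem:structure}
For every $c$-CNF $\Psi$ there are a set $U$ of at most $(3cQ)^c$ variables and at most $(2cQ)^c$ matchings, all on the variables of $\Psi$, with the following property. If $\Psi(w)=1$, then either $w$ satisfies one of the matchings or $U$ is a certificate for $\Psi$ at $w$.
\end{lemma}

\begin{proof}
We prove the bounds $(3cQ)^j$ and $(2cQ)^j$ for CNFs of width $j\le c$, by induction on $j$. If $\Psi$ is constant, take $U=\varnothing$ and no matchings. This covers $j=0$.

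Otherwise, choose a maximal family of variable-disjoint clauses of $\Psi$. If it has at least $Q$ members, use $Q$ of them as the only matching. If it has fewer, its variables form a set $U_0$ of size at most $cQ$ that meets every clause. For each literal $\ell$ on $U_0$, let $\Psi_\ell$ consist of the clauses containing $\ell$, with $\ell$ deleted. Then
\[
\Psi=\bigwedge_{\ell}(\ell\vee\Psi_\ell).
\]
Apply the induction hypothesis to each of the at most $2cQ$ formulas $\Psi_\ell$. Collect all their matchings, and let $U$ be the union of $U_0$ and their sets $U_\ell$. There are at most $(2cQ)^j$ matchings, and $|U|\le cQ+2cQ(3cQ)^{j-1}\le(3cQ)^j$.

Suppose that $\Psi(w)=1$ and $w$ satisfies none of the matchings. For each $\ell$, either $\ell$ is true at $w$, which $U_0$ certifies, or $\Psi_\ell(w)=1$, which $U_\ell$ certifies. Hence $U$ certifies $\Psi(w)=1$.
\end{proof}

\section{Hardness against ORs of narrow CNFs}

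This section and the next prove the following theorem.

\begin{theorem}\label{thm:core}
Fix integers $A,c,D\ge1$. There is a polynomial-time reduction from an $\NP^{\NP}$-hard promise problem that outputs an integer $a$ and a DNF $f$ on at most $2^{a/2}$ variables. Writing $M=2^{Da}$, it satisfies:
\begin{itemize}
\item[$\circ$] \textnormal{YES:} $f$ has a DNF with at most $M^2$ literals.
\item[$\circ$] \textnormal{NO:} Neither $f$ nor $\neg f$ is an OR of at most $2M^A$ $c$-CNFs.
\end{itemize}
The reduction can be taken to be either
\begin{enumerate}
\item[(a)] randomized, with error $o(1)$, and with an output of between $M^{A+1}$ and $M^{A+2}$ literals; or
\item[(b)] deterministic, with an output of at most $M^{O(1)}$ literals.
\end{enumerate}
In both cases $M$ is polynomial in the input length, and $a$ may be assumed to exceed any given constant.
\end{theorem}

\subsection{The construction}

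\paragraph{Parameters.}
Apply Theorem~\ref{thm:mmww} with $\delta=1/(10Ac^2)$, and let $(\varphi,k)$ be an instance. Set
\begin{gather*}
\tau=4/\delta,\qquad L=2b+2A+2c\tau+6,\qquad a=L\lceil\log n\rceil,\qquad \nu=Da,\qquad M=2^\nu,\\
m=k\lceil n^\delta\rceil+1,\qquad Q=\lceil n^{1/(2c)}\rceil.
\end{gather*}
Let $z=A+1$ in case (a) and $z=2ALD$ in case (b). Note that $z$ is a constant, $M\ge n^{LD}$, and $m\le3n^{2\delta}$.

\paragraph{Tables.}
A \emph{table} is a matrix in $\zo^{m\times n}$. It is \emph{dense} if each column has at most $n^\delta$ zeros. The construction takes a table $T_i(\alpha)$ for each $i\in[z]$ and $\alpha\in\zo^\nu$. We choose these in Section~\ref{sec:tables}.

\paragraph{The function.}
There are $z$ blocks of variables. Block $i$ consists of
\begin{itemize}
\item[$\circ$] an \emph{index} $u^i\in\zo^\nu$;
\item[$\circ$] a matrix $X^i\in\zo^{m\times n}$, with rows $X^i_1,\dots,X^i_m$;
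\item[$\circ$] a copy $y^{i,j,r}$ of the variables $y$, for each column $j\in[n]$ and row $r\in[m]$.
\end{itemize}
The variables $X^i_{r,j}$ and $y^{i,j,r}$, over all $r$, \emph{belong to column} $(i,j)$. This column is \emph{faulty} if the $j$th columns of $X^i$ and $T_i(u^i)$ differ. Define $f_0=\Gamma\vee B$, where
\begin{align*}
\Gamma&=[\text{no column is faulty}],\\
B&=\bigvee_{i,j,r}\big([\text{column $(i,j)$ is faulty}]\wedge\varphi(X^i_r,y^{i,j,r})\big).
\end{align*}
Finally, let $f=f_0\vee h$. Here $h$ is the OR of $R:=A\nu+2$ parities, each on $2c$ new variables. The only purpose of $h$ is to make $\neg f$ hard.

\paragraph{Size.}
The number of variables is $O(n^{b+2})\le2^{a/2}$. We write $\Gamma$ as a DNF with $M^z$ terms, one for each value of the indices. Each has $z(\nu+mn)\le M/3$ literals.

A term of $B$ specifies a value of $u^i$, one wrong entry in column $j$, and a term of $\varphi$. So $B$ has at most $zMnm^2n^b$ terms, each with at most $\nu+4$ literals. The function $h$ has a DNF with $O(\nu)$ literals. Together, $B$ and $h$ use at most $M^2/2$ literals.

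The reduction outputs $\Gamma\vee B\vee h$. It has between $M^z$ and $M^{z+1}$ literals, as required in both cases.

\subsection{The YES case}

\begin{lemma}\label{lem:yes}
If $(\varphi,k)$ is a YES instance and all tables are dense, then $f$ has a DNF with at most $M^2$ literals.
\end{lemma}

\begin{proof}
Let $S$ be the set of ones of an accepted string, with $|S|\le k$. Define
\[
\Gamma'=\bigvee_{(r_1,\dots,r_z)\in[m]^z}\ \bigwedge_{i\in[z]}\ \bigwedge_{j\in S}X^i_{r_i,j}.
\]
A dense table has at most $kn^\delta<m$ zeros in the columns of $S$, so one of its rows is all ones on $S$. Therefore $\Gamma$ implies $\Gamma'$.

Conversely, suppose that $\Gamma'$ holds. By monotonicity, each block $i$ has an accepted row $X^i_{r_i}$. If no column is faulty, then $\Gamma$ holds. If column $(i,j)$ is faulty, then $B$ holds, since $\varphi(X^i_{r_i},y^{i,j,r_i})=1$. Thus $f=\Gamma'\vee B\vee h$.

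Since $n^z\le M^{2A}$, we have $m^z\le3^zM^{4\delta A}\le3^zM^{0.4}$. So $\Gamma'$ has at most $m^zzk\le M$ literals.
\end{proof}

\subsection{The NO case}

Throughout this subsection, $(\varphi,k)$ is a NO instance. We first show that every certificate on $\Gamma$ is long in every block.

\begin{lemma}\label{lem:cert}
Suppose that $\Gamma(w)=1$ and $U$ is a certificate for $f_0$ at $w$. Then $U$ contains more than $K-1$ variables from each block.
\end{lemma}

\begin{proof}
Fix a block $i$. Let $J$ be the set of $j$ such that some variable of $U$ belongs to column $(i,j)$. Suppose that $|J|\le K-1$, and pick $j_0\notin J$. We change $w$ only on variables that belong to columns $(i,j)$ with $j\notin J$.

Set column $j_0$ of $X^i$ to any value that makes it faulty. Set all other columns of $X^i$ outside $J$ to zero. Each row $X^i_r$ now has at most $|J|+1\le K$ ones, so there is a $y_r$ with $\varphi(X^i_r,y_r)=0$. Set $y^{i,j,r}=y_r$ for all $r$ and all $j\notin J$.

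There is a faulty column, so $\Gamma=0$. Every faulty column is of the form $(i,j)$ with $j\notin J$, so $B=0$. The new input agrees with $w$ on $U$, a contradiction.
\end{proof}

The following definition is the property that we need from the tables.

\begin{definition}\label{def:spread}
Let $\mu$ be a distribution on $\Gamma^{-1}(1)$ under which the blocks are independent. It is \emph{$\theta$-spread} if the following holds for every matching. The event that the matching is satisfied is covered by at most $z$ events. Each of these depends only on some nonempty set $I$ of blocks that the matching mentions, and has probability at most $\theta^{|I|}$.
\end{definition}

\begin{lemma}\label{lem:cover}
Let $\mu$ be $\theta$-spread, and let $H=z(2cQ)^c$. If a $c$-CNF $\Psi$ implies $f_0$, then $\Pr_\mu[\Psi=1]\le(H\theta)^z$.
\end{lemma}

\begin{proof}
Fix all but $q$ blocks to values in their supports. We show by induction on $q$ that $\Psi$ then holds with probability at most $(H\theta)^q$. The case $q=0$ is trivial.

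For $q\ge1$, apply Lemma~\ref{lem:structure} to the restriction of $\Psi$. The resulting set $U$ has size $O(\sqrt n)$, which is less than $K-1$. Suppose that $U$ certified the restricted CNF at a satisfying point of the support. Then $U$ and the fixed blocks would form a certificate for $f_0$ that violates Lemma~\ref{lem:cert} in an unfixed block. So every satisfying point of the support satisfies one of the at most $(2cQ)^c$ matchings.

These matchings mention only unfixed blocks. Hence the event $\Psi=1$ is covered by at most $H$ events $\mathcal E$, each depending on a nonempty set $I$ of unfixed blocks and having probability at most $\theta^{|I|}$. Condition on the values of the blocks in $I$ and apply the induction hypothesis. This gives
\[
\Pr[\mathcal E\text{ and }\Psi=1]\le\theta^{|I|}(H\theta)^{q-|I|}\le H^{q-1}\theta^q.
\]
Summing over the events $\mathcal E$ completes the induction.
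\end{proof}

\begin{lemma}\label{lem:neg}
The function $\neg f$ is not an OR of at most $2M^A$ $c$-CNFs.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cert}, $f_0$ is not constant. Fix its variables to a $0$-input, so that $\neg f$ becomes $\neg h$. This function has $2cR$ variables and $2^{2cR-R}$ satisfying assignments, no two of which are neighbors. By Fact~\ref{fact:ppz}, a $c$-CNF that implies $\neg h$ covers at most $2^{2cR-2R}$ of them. So at least $2^R=4M^A$ such CNFs are needed.
\end{proof}

\section{Choosing the tables: Proof of Theorem~\ref{thm:core}}\label{sec:tables}

Let $p$ be the power of two in the interval $(1/(8k),1/(4k)]$. In both constructions, each table entry is initially zero with probability $p$. We use three estimates.
\begin{enumerate}
\item A column has $mp\le n^\delta/3$ zeros in expectation.
\item At most $z\nu\le Q/2$ clauses of a matching mention an index variable.
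\item We have $p^cQ\ge(8n^\delta)^{-c}n^{1/(2c)}=\Omega(n^{0.4/c})$.
\end{enumerate}

\begin{lemma}[Random tables]\label{lem:random}
Choose all entries of all tables independently. With probability $1-o(1)$, every table is dense and there is a $(Q/M)$-spread distribution.
\end{lemma}

\begin{proof}
By the Chernoff bound, a column has more than $n^\delta$ zeros with probability $\exp(-\Omega(n^\delta))$. There are polynomially many columns, so all tables are dense with probability $1-o(1)$.

For the analysis only, also choose for each $i$ and $\alpha$ an independent uniform assignment $Y_i(\alpha)$ to the $y$-variables of block $i$. Under $\mu$, block $i$ takes the value $(\alpha_i,T_i(\alpha_i),Y_i(\alpha_i))$, where the $\alpha_i$ are independent and uniform.

Fix a matching, and let $I_0$ be the set of blocks that it mentions. Call a collection of tuples $(\alpha_i)_{i\in I_0}$ \emph{separated} if any two of them differ in every coordinate. Fix a separated collection of $Q$ tuples. Consider the pairs consisting of one of these tuples and one clause with no index variable. There are at least $Q^2/2$ such pairs, and distinct pairs involve disjoint sets of random bits. In each pair, the tuple falsifies the clause with probability at least $p^c$. So the probability that all $Q$ tuples satisfy the matching is at most
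\[
\exp(-p^cQ^2/2)=\exp\big(-\Omega(Qn^{0.4/c})\big).
\]
The number of choices of a matching and a collection is $\exp(O(Q\log n))$. Thus, with probability $1-o(1)$, no matching is satisfied by $Q$ separated tuples.

Assume this event. Given a matching, take a maximal separated collection of tuples that satisfy it. It has fewer than $Q$ members, and every satisfying tuple agrees with a member in some coordinate. For $i\in I_0$, let $\mathcal E_i$ be the event that $\alpha_i$ equals the $i$th coordinate of a member. These events cover the satisfying tuples. Each depends on one block and has probability at most $Q/M$.
\end{proof}

\begin{lemma}[Explicit tables]\label{lem:explicit}
One can construct, in deterministic polynomial time, dense tables that admit an $n^{-2}$-spread distribution.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field with $2^{2\lceil\log n\rceil}$ elements, and assign distinct elements of $\mathbb F$ to the $mn$ positions of a table. Since $\nu\ge2c\tau\lceil\log n\rceil$, a prefix of $\alpha$ specifies a polynomial over $\mathbb F$ of degree less than $c\tau$. Let an entry of $T(\alpha)$ be zero exactly when the value of this polynomial at that position lies in a fixed subset of $\mathbb F$ of density $p$. For uniform $\alpha$, the entries are $c\tau$-wise independent.

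By Fact~\ref{fact:br}, a column has more than $n^\delta$ zeros with probability $O(n^{-\delta\tau/2})=O(n^{-2})$. So $T(\alpha)$ is dense for at least half of all $\alpha$; call these $\alpha$ \emph{good}. Let $T_i(\alpha)=T(\alpha)$ if $\alpha$ is good, and let $T_i(\alpha)$ be the all-ones table otherwise. Under $\mu$, each block independently has a uniform good index, the corresponding table, and uniform $y$-variables.

Fix a matching. At least $Q/2^{z+1}$ of its clauses have no index variable and mention exactly the same set $I$ of blocks. We have $1\le|I|\le c$. Let $\mathcal E$ be the event that all these clauses hold.

First draw the indices uniformly from $\zo^\nu$ and use the tables $T(\alpha)$. The events that the chosen clauses are falsified are $\tau$-wise independent, and each has probability at least $p^c$. Their expected number is $\Omega(n^{0.4/c})$. By Fact~\ref{fact:br}, none occurs with probability $O(n^{-0.2\tau/c})=O(n^{-8c})$. Conditioning the indices in $I$ to be good multiplies this by at most $2^c$. Hence $\Pr_\mu[\mathcal E]\le n^{-2c}\le(n^{-2})^{|I|}$.
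\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Use the tables of Lemma~\ref{lem:random} in case (a) and those of Lemma~\ref{lem:explicit} in case (b). Lemma~\ref{lem:yes} handles YES instances, and Lemma~\ref{lem:neg} handles $\neg f$ on NO instances.

Suppose that, on a NO instance, $f$ is an OR of at most $2M^A$ $c$-CNFs. Setting the variables of $h$ to zero shows that $f_0$ is too. These CNFs cover the support of $\mu$, so Lemma~\ref{lem:cover} gives
\[
(H\theta)^z\ge\frac1{2M^A}.
\]
Recall that $H=O(\sqrt n)$. In case (a) we have $H\theta\le n^2/M$ and $z=A+1$. The left side is then at most $n^{2A+2}M^{-A-1}$, which is too small because $M\ge n^{2A+6}$. In case (b) we have $H\theta\le1/n$ and $M\le n^{1.5LD}$. The left side is then at most $n^{-2ALD}\le M^{-4A/3}$, which is again too small.
\end{proof}

\section{Raising the depth: Proofs of Theorems~\ref{thm:main} and~\ref{thm:det}}

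We write $f\circ g$ for the function obtained by replacing each variable of $f$ with a copy of $g$ on its own variables.

\begin{lemma}\label{lem:lift}
Fix integers $d\ge3$ and $A\ge1$. There are integers $c$ and $D$ such that, for all large $a$ and $M=2^{Da}$, some function $g$ has the following properties.
\begin{enumerate}
\item Both $g$ and $\neg g$ have depth-$(d-1)$ formulas with an AND at the top and at most $M^{2d-4}$ leaves. These can be constructed in time $M^{O(1)}$.
\item Let $f$ have at most $2^{a/2}$ variables. If $f\circ g$ has a depth-$d$ circuit with at most $M^A$ gates, then $f$ or $\neg f$ is an OR of at most $2M^A$ $c$-CNFs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=d-2$, and take $\kappa$ from Fact~\ref{fact:switch}. Set
\[
D=\lceil4\kappa(3A)^{e-1}\rceil,\qquad c=16AD,\qquad\nu=Da,\qquad t=3A\nu,\qquad\lambda=\frac1{\kappa t^{e-1}}.
\]
The input to $g$ consists of $a$ \emph{address groups}, each with $D\nu^{e-1}$ bits, and $2^a$ \emph{data bits}. The parities of the groups form an address in $\zo^a$, and $g$ outputs the data bit at that address.

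\paragraph{Formulas for $g$.}
Split each group into $D$ pieces of $\nu^{e-1}$ bits, giving $\nu$ pieces in all. In terms of the data bits and the parities of the pieces, both $g$ and $\neg g$ are CNFs with $2^\nu$ clauses of width $\nu+1$. There is one clause for each value of the $\nu$ parities.

The parity of a piece, or its negation, is a tree of $\nu$-ary parities of height $e-1$. Write successive levels alternately as DNFs and CNFs, and merge adjacent layers. This gives a depth-$e$ formula with an OR at the top and at most $(\nu2^\nu)^{e-1}$ leaves. For $e=1$ it is a single literal. Substituting into the clauses and merging the ORs gives depth $e+1=d-1$ and $M^e\nu^{O(1)}\le M^{2e}$ leaves.

\paragraph{The first restriction.}
Take a depth-$d$ circuit for $f\circ g$ with at most $M^A$ gates. After negating it and $f$ if necessary, its top gate is an OR. After merging ORs, it is an OR of some literals and at most $M^A$ ANDs. Each input to these ANDs has depth at most $e$.

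Apply a random restriction that leaves each variable free with probability $\lambda$. By Fact~\ref{fact:switch}, all inputs to the ANDs have decision trees of depth at most $t$, except with probability $\kappa M^{2A}2^{-t}=o(1)$.

Now consider one copy of $g$. Since $\lambda D\nu^{e-1}\ge4$, an address group is completely fixed with probability at most $\exp(-4)$. More than $a/2$ groups are completely fixed with probability at most $2^a\exp(-2a)\le2^{-a}$. Otherwise, at least $2^{a/2}$ addresses can still be reached by setting the free address bits.

Call a reachable address \emph{usable} if its data bit is free. Each is usable independently with probability $\lambda\ge a^{-O(1)}$. By the Chernoff bound, there are at least $2^{a/3}$ usable addresses, except with probability $2^{-a}$. There are at most $2^{a/2}$ copies of $g$. We can therefore fix a restriction for which all the trees are shallow and every copy has at least $2^{a/3}$ usable addresses.

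\paragraph{The second restriction.}
Independently in each copy of $g$, choose a uniformly random usable address. Set the free address bits to reach it, keep its data bit, and set the other free data bits to zero. Each copy of $g$ now equals its kept bit, so the circuit computes $f$.

Any given variable is kept with probability at most $2^{-a/3}$. Exactly one is kept per copy, and the copies are independent. So a path in one of the decision trees contains more than $c$ kept variables with probability at most
\[
\big(t2^{-a/3}\big)^{c+1}\le2^{-a(c+1)/4}.
\]
There are at most $M^A2^t=2^{4ADa}=2^{ac/4}$ paths. By a union bound, some choice leaves at most $c$ kept variables on every path.

Each tree is then a $c$-CNF, and so is each AND of such trees. The literals feeding the top gate become constants or literals of $f$, of which there are at most $2\cdot2^{a/2}+2\le M^A$. Thus $f$ is an OR of at most $2M^A$ $c$-CNFs.
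\end{proof}

\subsection{Putting it all together}

Fix $d\ge3$ and an integer $A_0\ge1$. Take $c$ and $D$ from Lemma~\ref{lem:lift} with exponent $A_0$, and run the reduction of Theorem~\ref{thm:core} with parameters $A_0,c,D$. Replace each literal of the output DNF by the formula for $g$ or $\neg g$. The top ANDs merge into the terms, so the result is a depth-$d$ formula $F$ for $f\circ g$. Its number of leaves $N$ is at least the number of literals in the DNF, and at most $M^{2d-4}$ times that number.

On a YES instance, the same substitution applied to the small DNF gives an equivalent depth-$d$ formula with at most $M^{2d-2}$ leaves. On a NO instance, Lemma~\ref{lem:lift} shows that every equivalent depth-$d$ circuit has more than $M^{A_0}$ gates.

\paragraph{Proof of Theorem~\ref{thm:main}.}
Use case (a) with $A_0=\lceil2d/\eps\rceil$. Then $M^{A_0+1}\le N\le M^{A_0+2d-2}$. Hence $M^{2d-2}\le N^\eps$ and $M^{A_0}\ge N^{1-\eps}$.\qed

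\paragraph{Proof of Theorem~\ref{thm:det}.}
Use case (b) with $A_0=\lceil A(2d-2)\rceil$, and let $s=M^{2d-2}$. Then $M^{A_0}\ge s^A$. Since $N\le M^{O(1)}$, we have $s\ge N^\eta$ for a constant $\eta>0$.\qed

\section{One more layer: Proof of Proposition~\ref{prop:alg}}\label{sec:alg}

By also running the algorithm on $\neg f$, we may assume that the promised circuit has an OR at the top. Keep a list of inputs, initially empty. Let $\mathcal V$ be the set of descriptions of depth-$d$ circuits that have an OR at the top, have at most $s$ gates, and agree with $f$ on the list. With an $\NP$ oracle we can sample uniformly from $\mathcal V$ \cite{BGP}.

Let $r=v+2$. In each round, draw $r^2$ independent samples $C_{ij}$ and form
\[
C=\bigwedge_{i=1}^r\bigvee_{j=1}^rC_{ij}.
\]
After merging ORs, $C$ has depth $d+1$ and $O(v^2s)$ gates. Use the oracle to test whether $C$ equals $f$. If it does, output $C$. Otherwise, find a counterexample and add it to the list.

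Call $x$ \emph{settled} if at most a $1/(2r)$ fraction of $\mathcal V$ errs on it. For settled $x$, the circuit $C$ errs with probability at most $r(2r)^{-r}\le2^{-r}$ if $f(x)=1$, and at most $2^{-r}$ if $f(x)=0$. So with probability at least $3/4$, it is correct on every settled input. In that event, any counterexample removes at least a $1/(2r)$ fraction of $\mathcal V$. The promised circuit is never removed, and $\log|\mathcal V|$ is polynomial in $s$ and $v$. The algorithm therefore halts within polynomially many rounds with high probability.\qed

\end{document}
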